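\documentclass[reqno,tbtags,a4paper,12pt]{amsart}

\usepackage[in]{fullpage}
\usepackage{amsmath,amssymb,amsthm,amsfonts}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\kk}{\Bbbk}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\OP}{\mathbb{OP}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\link}{\mathop{\mathrm{link}}\nolimits}
\newcommand{\st}{\mathop{\mathrm{star}}\nolimits}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{propos}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{defin}[theorem]{Definition}

\numberwithin{equation}{section}

\title[Extremal simplicial complexes are homology manifolds]{Minimal cohomology projective planes and other extremal simplicial complexes are homology manifolds}
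\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Minimal triangulation, manifold like a projective plane, octonionic projective plane, homology manifold, cup product, face ring, covering type}

\subjclass[2020]{57Q15, 05E45, 13F55, 57P05}

\begin{document}

\begin{abstract}
In 1991 Arnoux and Marin showed that a simplicial complex needs at least $3m+3$ vertices to carry a mod~$2$ cohomology class of even degree~$m$ with non-zero square. The bound is attained by the minimal triangulations of manifolds like projective planes. We prove that every complex attaining it is a closed mod~$2$ homology $2m$-manifold, so that $m$ is $1$, $2$, $4$, or~$8$. Nothing is assumed about the dimension, the links, or the rest of the cohomology of the complex. In particular, a $15$-vertex complex with a non-zero square of a mod~$2$ class of degree~$4$ is a combinatorial $8$-manifold, and a $27$-vertex complex with the integral cohomology ring of the octonionic projective plane is a closed topological $16$-manifold. These results follow from a general rigidity theorem: if the rank of a cup product pairing of an arbitrary $n$-vertex complex reaches K\"uhnel's bound for the Betti numbers of $n$-vertex manifolds, then the complex is a homology manifold. This holds over every field in the middle degree, and over the field of two elements in all degrees. The proof is based on the study of the face ring as a module over a generic polynomial subring.
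\end{abstract}

\maketitle

\section{Introduction}\label{section_intro}

All simplicial complexes in this paper are finite, all manifolds are closed, and $\F$ denotes a field.

Our starting point is a theorem of Brehm and K\"uhnel~\cite{BrKu87}.

\begin{theorem}[Brehm--K\"uhnel]\label{thm_BK}
A combinatorial $d$-manifold that is not a PL sphere has at least $3d/2+3$ vertices. If it has exactly $3d/2+3$ vertices, then $d\in\{2,4,8,16\}$ and the manifold is `like a projective plane', i.\,e., carries a PL Morse function with three critical points.
\end{theorem}

Novik~\cite{Nov98} obtained an analogue for homology manifolds. Equality occurs in each of the four dimensions.
\begin{description}
\item[$\boldsymbol{d=2,4}$] The only examples are the triangulations~$\RP^2_6$ and~$\CP^2_9$ of the real and complex projective planes, see~\cite{KuLa83,ArMa91}.
\item[$\boldsymbol{d=8}$] The first examples are due to Brehm and K\"uhnel~\cite{BrKu92}, and Gorodkov~\cite{Gor19} identified them with~$\HP^2$. Many more were found by Gaifullin~\cite{Gai23b}.
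\item[$\boldsymbol{d=16}$] Gaifullin~\cite{Gai22} found more than $10^{103}$ examples. In~\cite{Gai23a} he reduced the possible symmetry groups to a list of~$26$, also for $\Z$-homology manifolds.
\end{description}

Arnoux and Marin~\cite[\S\,20]{ArMa91} discovered that the number $3d/2+3$ is dictated by the cohomology ring alone.

\begin{theorem}[Arnoux--Marin]\label{thm_AM}
Let $m>0$ be even, and let $K$ be a simplicial complex such that $H^*(K;\F_2)$ has a subring $\F_2[a]/(a^3)$ with $\deg a=m$. Then the number of vertices of~$K$ is at least $3m+3$. In the case of equality, of any two complementary sets of vertices exactly one is a simplex.
\end{theorem}

This raises the question of which complexes attain the bound. In the form given to it in~\cite{Gai23a,Gai23b}, a conjecture going back to~\cite[\S\,20, Conjecture~0]{ArMa91} says that such a complex is a combinatorial manifold, provided that it is a $\Z$-homology manifold. This was known for $d\le 4$, see~\cite[\S\S\,19,\,21]{ArMa91}, and for $d=8$ when the complex has more than three symmetries, see~\cite{Gai23b}. We show that the local structure of a homology manifold need not be assumed: it is forced by a single non-zero cup product.

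\begin{theorem}\label{thm_planes}
Suppose that $m\ge 1$ and $K$ is a simplicial complex, of any dimension, with $3m+3$ vertices. Suppose that $ab\ne 0$ for some $a,b\in H^m(K;\F_2)$.
\begin{enumerate}
\item $K$ is an $\F_2$-homology $2m$-manifold, $H^*(K;\F_2)=\F_2[a]/(a^3)$, and $m\in\{1,2,4,8\}$.
\item If $m\le 4$, then $K$ is a combinatorial manifold. Thus $K$ is $\RP^2_6$, or $\CP^2_9$, or a combinatorial $8$-manifold like the quaternionic projective plane.
\item If $m=8$ and $\langle a'b',z\rangle=1$ for some $a',b'\in H^8(K;\Z)$ and $z\in H_{16}(K;\Z)$, then $K$ is a $\Z$-homology manifold, and $|K|$ is a simply connected topological $16$-manifold with the integral cohomology ring of~$\OP^2$.
\end{enumerate}
\end{theorem}

For instance, every $27$-vertex complex homotopy equivalent to~$\OP^2$ is a triangulated manifold, and the list of symmetry groups from~\cite{Gai23a} applies to it.

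Theorem~\ref{thm_planes} can be turned into a statement about set systems in which the hypotheses involve no topology.

\begin{cor}\label{cor_sets}
Let $V$ be a set of $3m+3$ elements, $m\ge1$, and let $\CN$ be a family of $(m+2)$-element subsets of~$V$ with the following properties:
\begin{itemize}
\item[(a)] any two members of~$\CN$ intersect,
\item[(b)] each $(m+3)$-element subset of~$V$ contains an even number of members of~$\CN$,
\item[(c)] for some $\tau\in\CN$, some distinct $u,w\in\tau$, and some $v\notin\tau$, there is an odd number of ordered partitions $V\setminus(\tau\cup\{v\})=D\sqcup D'$ such that $D\cup\{v,w\}\in\CN$ and $D'\cup\{v,u\}\in\CN$.
\end{itemize}
Then $m\in\{1,2,4,8\}$, and the complements of the members of~$\CN$ are the maximal simplices of an $\F_2$-homology $2m$-manifold with cohomology ring $\F_2[a]/(a^3)$.
\end{cor}

The computer searches in~\cite{Gai22,Gai23b} produce families that satisfy~(a) and~(b) by construction. So one parity check certifies the mod~$2$ homology of all links at once.

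The same phenomenon occurs far beyond projective planes. Let $1\le p\le q$ and $d=p+q$, and put
\begin{equation*}
C_{p,q}=\binom{d+1}{p+1}\quad\text{if }p=q,\qquad C_{p,q}=\binom{d+2}{p+1}\quad\text{if }p<q.
\end{equation*}
K\"uhnel conjectured (see~\cite{Kuh95} and~\cite[Conjecture~18]{Lut05}) that the $p$th Betti number of an $n$-vertex triangulated $d$-manifold does not exceed $\binom{n-q-2}{p+1}/C_{p,q}$. For $p=q=1$ this is Heawood's inequality. The case $p=q$ was settled by Novik and Swartz~\cite{NoSw09a,NoSw09b}; for $p<q$, see~\cite{NoSw09b,Mur15,Adi18}. We are interested in arbitrary complexes whose cup product reaches this bound.

\begin{defin}\label{defin_extremal}
Let $1\le p\le q$ and let $\beta$ be a positive integer. An $n$-vertex simplicial complex~$K$ is called \textit{extremal of type $(p,q,\beta)$ over}~$\F$ if
\begin{equation}\label{eq_extremal}
\binom{n-q-2}{p+1}=C_{p,q}\,\beta
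\end{equation}
and, for some $z\in H_{p+q}(K;\F)$, the pairing
\begin{equation}\label{eq_pairing}
H^p(K;\F)\times H^q(K;\F)\to\F,\qquad (a,b)\mapsto\langle ab,z\rangle,
\end{equation}
has rank at least~$\beta$.
\end{defin}

This property depends only on the number of vertices and the cohomology ring. The complexes in Theorem~\ref{thm_planes} are exactly the extremal complexes of type~$(m,m,1)$ over~$\F_2$. The following rigidity theorem is the main result of the paper.

\begin{theorem}\label{thm_main}
Suppose that $K$ is an extremal complex of type $(p,q,\beta)$ over~$\F$, where either $p=q$ or $\F=\F_2$. Then $K$ is a $(p+1)$-neighborly orientable $\F$-homology $(p+q)$-manifold, and $\dim H^p(K;\F)=\beta$.
\end{theorem}

The least number of vertices of a complex homotopy equivalent to a given space is the \textit{covering type} of Karoubi and Weibel~\cite{KaWe16}, see~\cite{GMP20}.

\begin{cor}\label{cor_models}
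\begin{enumerate}
\item Let $M$ be a connected orientable $2k$-manifold such that $\binom{n-k-2}{k+1}=\binom{2k+1}{k+1}\dim H^k(M;\Q)>0$. Then every $n$-vertex simplicial complex homotopy equivalent to~$M$ is a $\Z$-homology manifold. If $k\ne 2$, it is a topological manifold.
\item The covering type of $S^2\times S^2$ is equal to~$11$.
\end{enumerate}
\end{cor}

Assertion~(1) applies, for example, to $S^3\times S^3$ with $n=13$ and to the K3 surface with $n=16$. Triangulations with these numbers of vertices exist, see~\cite{Lut05,CaKu01}.

\begin{remark}
The closest earlier results on arbitrary complexes are Theorem~\ref{thm_AM}, the analysis of nine-vertex complexes in~\cite{ArMa91}, the cohomological estimates in~\cite{KaWe16,GMP20}, and the computation of the covering types of surfaces by Borghini and Minian~\cite{BoMi19}. The latter paper shows that~\eqref{eq_extremal} cannot be replaced with mere minimality of the number of vertices: the orientable surface of genus two has covering type~$9$, while its triangulations need $10$ vertices.
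\end{remark}

\begin{remark}
Assertion~(2) of Theorem~\ref{thm_planes} contains the case $d=8$ of the conjecture mentioned above. The last step there, from a homology manifold to a combinatorial one, is a direct application of a theorem of Bagchi and Datta~\cite{BaDa05}. That theorem does not reach $d=16$, and we do not prove that the links in assertion~(3) are PL spheres. Nor do we decide which of the manifolds classified by Kramer~\cite{Kra03} occur. In particular, the conjecture of~\cite{Gai22} that the known $27$-vertex complexes triangulate~$\OP^2$ is not settled here.
\end{remark}

To prove Theorem~\ref{thm_main}, we choose a cycle representing~$z$ and, for each vertex~$v$, count the simplices of this cycle that contain~$v$ and those that do not. Both numbers are ranks of modules over a polynomial ring. We estimate them by two different means:
\begin{itemize}
\item the first number is bounded from below by the dimension of an Artinian Gorenstein algebra attached to the vertex,
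\item the second number is bounded from above by exhibiting generators and Koszul relations in the face ring of the complement of the vertex.
\end{itemize}
After summation over~$v$ the two estimates meet. Equality in the first one makes the links of the cycle homology spheres, and equality in the second one shows that $K$ has no simplices outside the cycle.

Sections~\ref{section_complexes} and~\ref{section_rings} collect the necessary facts about simplicial complexes and face rings. In Section~\ref{section_scheme} we reduce Theorem~\ref{thm_main} to Propositions~\ref{propos_links} and~\ref{propos_deletions}. Section~\ref{section_cocycles} expresses the cup product in terms of the face ring, and the two propositions are proved in Sections~\ref{section_links} and~\ref{section_deletions}. Theorem~\ref{thm_planes} and the corollaries are deduced in Section~\ref{section_planes}.

\section{Preliminaries on simplicial complexes}\label{section_complexes}

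\subsection{Homology manifolds}

Let $K$ be a simplicial complex on vertex set~$V$. For $\rho\in K$, we put
$$
\st(\rho,K)=\{\eta\colon \eta\cup\rho\in K\},\qquad \link(\rho,K)=\{\eta\in\st(\rho,K)\colon\eta\cap\rho=\varnothing\}.
$$
We write $K-v$ for the subcomplex of all simplices that do not contain a vertex~$v$. The complex is \textit{$k$-neighborly} if it contains all $k$-element subsets of~$V$. In this case its reduced homology vanishes in degrees less than $k-1$, and it is simply connected if $k\ge3$.

\begin{defin}
Let $R$ be a field or~$\Z$. A complex~$K$ all of whose maximal simplices have dimension~$d$ is an \textit{$R$-homology $d$-manifold} if the link of each non-empty simplex~$\rho$ has the $R$-homology of~$S^{d-|\rho|}$. It is a \textit{combinatorial $d$-manifold} if all these links are PL spheres.
\end{defin}

A connected $\F$-homology $d$-manifold with a non-zero $d$-cycle~$z$ over~$\F$ is called \textit{orientable}. By Poincar\'e duality, pairing~\eqref{eq_pairing} is then non-degenerate.

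We will use two recognition theorems. The first one is the main result of~\cite{BaDa05}. The second one follows from the double suspension theorem~\cite{Can79,Edw80}, see~\cite{GaSt80}.

\begin{theorem}[Bagchi--Datta]\label{thm_BD}
A combinatorial $j$-manifold that has the $\F_2$-homology of~$S^j$ and at most $j+8$ vertices is a PL sphere.
\end{theorem}

\begin{theorem}[Cannon, Edwards]\label{thm_CE}
A $\Z$-homology manifold of dimension at least~$5$ whose vertex links are simply connected is a topological manifold.
\end{theorem}

\begin{cor}\label{cor_BD}
An $\F_2$-homology $d$-manifold with at most $d+8$ vertices is a combinatorial manifold.
\end{cor}

\begin{proof}
A link of dimension $j=d-|\rho|$ has at most $d+8-|\rho|=j+8$ vertices. For $j=0$ it is a pair of points. If all links of dimension less than~$j$ are PL spheres, then a $j$-dimensional link is a combinatorial manifold, and Theorem~\ref{thm_BD} applies to it.
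\end{proof}

\subsection{Cochains}\label{subsection_cochains}

We use the augmented cochain complex. A $j$-cochain is an alternating function on $(j+1)$-tuples of vertices that vanishes on tuples with repetitions and on tuples that do not span a simplex. The usual formula for $\delta a$ is valid on every tuple contained in a simplex, with or without repetitions. Cup products of cochains are defined by the Alexander--Whitney formula for a fixed order on~$V$.

For a cochain~$a$ and an ordered simplex~$s$, we define a cochain~$a_s$ by $a_s(\eta)=a(s,\eta)$. Suppose that $a$ is a cocycle and $t$ is a simplex of dimension $i+1\ge0$. Expanding the equality $\delta a(t,\eta)=0$, we get
\begin{equation}\label{eq_contraction}
\sum_{\dim s=i}[t:s]\,a_s=(-1)^{i+1}\delta a_t\qquad\text{on }\st(t,K),
\end{equation}
where $[t:s]$ is the incidence number. In particular, for a vertex~$v$,
\begin{equation}\label{eq_local}
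a=\delta a_v\qquad\text{on }\st(v,K).
\end{equation}

\section{Preliminaries on face rings}\label{section_rings}

In this section $K$ is a simplicial complex on an $n$-element vertex set~$V$, and $z=\sum z_\sigma\sigma$ is a non-zero $d$-cycle of~$K$ with coefficients in~$\F$, where $d\ge1$. In particular, $n\ge d+2$. The $d$-simplices~$\sigma$ with $z_\sigma\ne0$ will be called \textit{facets of}~$z$. They generate a subcomplex $Z\subseteq K$. We denote by~$N$ the number of facets of~$z$ and by~$N_v$ the number of those that contain~$v$.

\subsection{Integration over a cycle}

Let $\kk$ be the field of rational functions over~$\F$ in independent variables~$u_{iv}$, where $0\le i\le d$ and $v\in V$. Let $U=\kk^{d+1}$, with basis $e_0,\ldots,e_d$, and let $u_v=\sum_iu_{iv}e_i$. Any $d+1$ of the vectors~$u_v$ are linearly independent. For an ordered $(d+1)$-tuple~$\sigma$, let $[\sigma]$ be the determinant of the vectors~$u_v$, $v\in\sigma$.

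Put $S=\kk[x_v\colon v\in V]$ with $\deg x_v=1$, and write $x_\rho=\prod_{v\in\rho}x_v$. The \textit{face ring} of~$K$ is $\kk[K]=S/I_K$, where $I_K$ is generated by the monomials~$x_\rho$ with $\rho\notin K$. Face rings of subcomplexes are also regarded as quotients of~$S$. Define linear forms~$\theta_i$ by
$$
\theta=\sum_{v\in V}x_vu_v=\sum_{i=0}^d\theta_ie_i.
$$
They generate a polynomial subring $P=\kk[\theta_0,\ldots,\theta_d]$ and an ideal~$(\theta)$ of~$S$. For each $d$-simplex~$\sigma$, there is a unique homomorphism of $P$-algebras $r_\sigma\colon S\to P$ that kills all~$x_v$ with $v\notin\sigma$. These variables generate its kernel. The elements $r_\sigma(x_v)$, $v\in\sigma$, are the coordinates of~$\theta$ in the basis $(u_v)_{v\in\sigma}$.

\begin{lem}\label{lem_rank}
The face ring of a complex generated by $k$ simplices of dimension~$d$ is a torsion-free $P$-module of rank~$k$.
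\end{lem}

\begin{proof}
The maps~$r_\sigma$ embed this ring into~$P^k$. The monomial~$x_\sigma$ goes to a non-zero multiple of the basis vector corresponding to~$\sigma$.
\end{proof}

The following localization formula goes back to Lee~\cite{Lee96} and Brion~\cite{Bri97}; for general cycles, see~\cite{AyMa16,APP21}. For $f\in S$, put
\begin{equation}\label{eq_integral}
\int f=\sum_\sigma\frac{z_\sigma\,r_\sigma(f)}{[\sigma]\,r_\sigma(x_\sigma)}\,.
\end{equation}
The summands do not depend on the orientations of the simplices.

\begin{propos}\label{propos_integral}
Formula~\eqref{eq_integral} defines a $P$-linear map $S\to P$ that lowers degrees by $d+1$ and vanishes on~$I_K$. Moreover, $\int x_\sigma=z_\sigma/[\sigma]$ for each $d$-simplex~$\sigma$.
\end{propos}

\begin{proof}
Only the inclusion $\int f\in P$ needs an argument. For a $(d-1)$-simplex~$\eta$, let $[\eta,\theta]\in P$ be the determinant of the vectors~$u_w$, $w\in\eta$, and~$\theta$. These linear forms are pairwise non-proportional. If $\sigma=(\eta,v)$, then $[\sigma]\,r_\sigma(x_v)=[\eta,\theta]$. So $\int f$ has at worst simple poles along the hyperplanes $[\eta,\theta]=0$, and the summands that can have a pole along a given hyperplane add up to
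$$
\frac1{[\eta,\theta]}\sum_vz_{(\eta,v)}\frac{r_{(\eta,v)}(f)}{r_{(\eta,v)}(x_\eta)}\,.
$$
On this hyperplane the last fraction does not depend on~$v$. Since $\sum_vz_{(\eta,v)}=0$, there is no pole.
\end{proof}

\subsection{Gorenstein quotients}

Let $I\subset S$ be the homogeneous ideal of all~$f$ such that $\int fg$ has zero constant term for every $g\in S$. It contains $I_K$ and~$(\theta)$, and $\int f=0$ for all $f\in I_{d+1}$. Put
$$
I^v=\{f\in S\colon x_vf\in I\},\qquad B=S/I,\qquad B^v=S/I^v.
$$
By construction, $\int fg$ and $\int x_vfg$ give perfect pairings
\begin{equation}\label{eq_duality}
B_j\times B_{d+1-j}\to\kk,\qquad B^v_j\times B^v_{d-j}\to\kk.
\end{equation}
The algebra~$B^v$ is a quotient of~$B$, and multiplication by~$x_v$ identifies~$B^v_j$ with $x_vB_j\subseteq B_{j+1}$. Also,
\begin{equation}\label{eq_intersection}
I_j=\bigcap_{v\in V}I^v_j\qquad\text{for }j\le d.
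\end{equation}

Recall Stanley's criterion~\cite[Theorem~II.5.1]{Sta96}: if $\kk[L]$ is a Gorenstein ring and $L$ is not a cone, then $L$ and all links in~$L$ have the $\kk$-homology of spheres of the respective dimensions.

\begin{propos}\label{propos_Gorenstein}
For every vertex~$v$, we have $N_v\ge\dim B^v$. If $N_v=\dim B^v>0$ for all $v\in V$, then $Z$ is an $\F$-homology $d$-manifold.
\end{propos}

\begin{proof}
If $N_v=0$, then $B^v=0$. Let $N_v>0$ and $M=\kk[\st(v,Z)]$. By Lemma~\ref{lem_rank}, $M$ is a torsion-free $P$-module of rank~$N_v$. The $P$-bilinear form $(f,g)=\int x_vfg$ is well defined on~$M$, and $B^v$ is a quotient of~$M$. Choose homogeneous elements $f_i,g_i\in M$ that lift dual bases of~$B^v$. Then $(f_i,g_j)$ is homogeneous of degree $\deg f_i-\deg f_j$ with constant term~$\delta_{ij}$. If the~$f_i$ are ordered by degree, the matrix of these elements is unitriangular, hence invertible over~$P$. Therefore the~$f_i$ are linearly independent over~$P$, and
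$$
M=\Bigl(\bigoplus_iPf_i\Bigr)\oplus M',\qquad M'=\{f\colon (f,g_j)=0\text{ for all }j\}.
$$
This gives $N_v\ge\dim B^v$.

If equality holds, then $M'$ is torsion-free of rank zero, so $M'=0$. Thus $M$ is free over~$P$ with basis~$(f_i)$, and $M/(\theta)M=B^v$. The socle of~$B^v$ is one-dimensional by~\eqref{eq_duality}, so $M$ is Gorenstein. Since $M=\kk[\link(v,Z)][x_v]$, the face ring of the link is Gorenstein too. The link carries a non-zero cycle of top dimension, so it is not a cone. It remains to apply Stanley's criterion to the links of all vertices.
\end{proof}

\subsection{A Lefschetz property}

The next proposition is needed only for $p<q$. It is a form of the Lefschetz theorem of Papadakis and Petrotou~\cite{PaPe20}, extended to cycles in~\cite{APP21}, and identity~\eqref{eq_KX} is due to Karu and Xiao~\cite{KaXi23}. We include a proof of exactly the version we use. Put $\ell=\sum_{v\in V}x_v$.

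\begin{propos}\label{propos_Lefschetz}
Suppose that $\F=\F_2$ and $2j<d$. Then multiplication by~$\ell$ is injective on~$B_j^v$ for each~$v$, and on~$B_j$.
\end{propos}

\begin{proof}
For a monomial $\nu=x_{w_0}\cdots x_{w_d}$, where repetitions are allowed, let $D$ be the product of the derivations $\partial/\partial u_{iw_i}$, $0\le i\le d$. We claim that, for each monomial~$\mu$ of degree $d+1$,
\begin{equation}\label{eq_KX}
D\int\mu=\begin{cases}\bigl(\int\sqrt{\mu\nu}\,\bigr)^2&\text{if $\mu\nu$ is the square of a monomial},\\ 0&\text{otherwise}.\end{cases}
\end{equation}
Since $z_\sigma^2=z_\sigma$ and squaring is additive, we may check this for each summand of~\eqref{eq_integral}, treating the~$u_{iv}$ and the~$\theta_i$ as independent variables. Fix~$\sigma$. If $\mu\nu$ involves a vertex outside~$\sigma$, both sides vanish. Otherwise, let $Y$ be the matrix $(u_{iw})_{w\in\sigma}$ and $y_w=r_\sigma(x_w)$, so that $y=Y^{-1}\theta$. In characteristic two,
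$$
\frac{\partial y}{\partial u_{iw}}=y_w\frac{\partial y}{\partial\theta_i}\,,\qquad
\frac1{[\sigma]}\frac{\partial[\sigma]}{\partial u_{iw}}=(Y^{-1})_{wi}=\frac{\partial y_w}{\partial\theta_i}\,.
$$
Hence, for any Laurent monomial~$G$ in the~$y_w$,
$$
\frac{\partial}{\partial u_{iw}}\frac{G}{[\sigma]}=\frac{\partial}{\partial\theta_i}\frac{y_wG}{[\sigma]}\,.
$$
The derivations $\partial/\partial y_w$ of~$\kk(y)$ over~$\kk$ commute and have zero squares, so $\prod_i\partial/\partial\theta_i=[\sigma]^{-1}\prod_w\partial/\partial y_w$. Writing $\mu\nu=\prod_{w\in\sigma}x_w^{k_w}$, we obtain
$$
D\,\frac{r_\sigma(\mu)}{[\sigma]\,r_\sigma(x_\sigma)}=\frac1{[\sigma]^2}\prod_{w\in\sigma}\frac{\partial y_w^{k_w-1}}{\partial y_w}
=\frac{r_\sigma(\mu\nu)}{[\sigma]^2\,r_\sigma(x_\sigma)^2}\prod_{w\in\sigma}(k_w-1),
$$
which proves~\eqref{eq_KX}.

Now let $f\in S_j$ and $\ell f\in I^v$. Any monomial~$\lambda$ of degree $d-j$ can be written as $x_w\lambda_1\lambda_2$ with $\deg\lambda_1=j$. Take $\nu=x_vx_w\lambda_1^2\lambda_2$. The polynomial~$f^2$ is a sum of squares of monomials whose coefficients are squares in~$\kk$, and such coefficients commute with~$D$. So~\eqref{eq_KX} gives
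$$
0=D\int x_v\lambda_2\,\ell f^2=\Bigl(\int x_v\lambda f\Bigr)^2,
$$
only the term~$x_w$ of~$\ell$ contributing. Thus $f\in I^v$. The assertion about~$B_j$ follows from~\eqref{eq_intersection}.
\end{proof}

\section{Scheme of proof of Theorem~\ref{thm_main}}\label{section_scheme}

From now until the end of Section~\ref{section_deletions}, $K$ satisfies the hypotheses of Theorem~\ref{thm_main}, and $d=p+q$. We fix a $d$-cycle~$z$, $p$-cocycles $a_1,\ldots,a_\beta$, and $q$-cocycles $b_1,\ldots,b_\beta$ such that
\begin{equation}\label{eq_dual}
\langle a_ib_k,z\rangle=\delta_{ik},
\end{equation}
and keep the notation of Section~\ref{section_rings}. The quotient $\bar S=S/(\theta)$ is a polynomial ring in $c=n-d-1\ge1$ variables. Put
$$
h_j=\dim\bar S_j=\binom{c+j-1}{j},\qquad
\gamma=\begin{cases}0&\text{if }p=q,\\ \binom{d+1}{p}\beta&\text{if }p<q,\end{cases}\qquad
\kappa=\begin{cases}1&\text{if }p=q,\\ 2&\text{if }p<q.\end{cases}
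$$
Since $h_{p+1}-h_p=\binom{c+p-1}{p+1}$ and $c+p-1=n-q-2$, condition~\eqref{eq_extremal} reads
\begin{equation}\label{eq_extremal2}
h_{p+1}-h_p=\binom{d+1}{p+1}\beta+\gamma.
\end{equation}
In particular, $c\ge2$. Define
\begin{align*}
\varepsilon&=2(h_0+\cdots+h_{p-1})+(q-p+1)h_p,\\
r&=h_p+(q-p)\gamma+\kappa\binom dp\beta.
\end{align*}
The theorem rests on the following two propositions.

\begin{propos}\label{propos_links}
For every $v\in V$, we have $\dim B^v=\varepsilon$. Besides, $K$ is $(p+1)$-neighborly and pairing~\eqref{eq_pairing} has rank exactly~$\beta$.
\end{propos}

\begin{propos}\label{propos_deletions}
For every $v\in V$, the $P$-module $\kk[K-v]$ is a quotient of a finitely generated torsion-free $P$-module of rank at most~$r$.
\end{propos}

They are linked by a numerical identity.

\begin{lem}\label{lem_identity}
$c\,\varepsilon=(d+1)r$.
\end{lem}

\begin{proof}
We have $c(h_0+\cdots+h_{p-1})=ph_p$, so
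$$
c\,\varepsilon=\bigl(2p+c(q-p+1)\bigr)h_p.
$$
Also, $(p+1)(h_{p+1}-h_p)=(c-1)h_p$.

If $p=q$, then~\eqref{eq_extremal} gives $(c-1)h_p=(d+1)\binom dp\beta$. Hence $(d+1)r=(2p+c)h_p$, as required.

If $p<q$, then~\eqref{eq_extremal} gives $(c-1)h_p=(d+2)\gamma$. Since $(d+1)\binom dp\beta=(q+1)\gamma$ and $(d+1)(q-p)+2(q+1)=(d+2)(q-p+1)$, we get
$$
(d+1)r=(d+1)h_p+(q-p+1)(c-1)h_p=\bigl(2p+c(q-p+1)\bigr)h_p.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
Let $Z_v\subseteq K-v$ be the complex generated by the facets of~$z$ that do not contain~$v$. (There are such facets, since $Z$ is not a cone.) Let $Q_v$ be the torsion-free module provided by Proposition~\ref{propos_deletions}. We have surjections
\begin{equation}\label{eq_surjections}
Q_v\to\kk[K-v]\to\kk[Z_v],
\end{equation}
and the last module has rank $N-N_v$ by Lemma~\ref{lem_rank}. Together with Propositions~\ref{propos_Gorenstein} and~\ref{propos_links}, this gives
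\begin{equation}\label{eq_two}
N_v\ge\varepsilon,\qquad N-N_v\le r.
\end{equation}
Each facet contains $d+1$ vertices and omits $c$ vertices. Summing~\eqref{eq_two} over~$v$, we obtain
$$
nc\,\varepsilon\le c(d+1)N\le n(d+1)r.
$$
By Lemma~\ref{lem_identity} the outer terms coincide. So both inequalities~\eqref{eq_two} are equalities for every~$v$.

By Proposition~\ref{propos_Gorenstein}, the first equality implies that $Z$ is an $\F$-homology $d$-manifold. The second one implies that the kernel of the composite map~\eqref{eq_surjections} has rank zero. As $Q_v$ is torsion-free, this kernel vanishes. Hence $K-v=Z_v\subseteq Z$ for all~$v$. The set~$V$ is not a simplex, since $K$ has non-trivial cohomology. Therefore $K=Z$.

Finally, $K$ is $(p+1)$-neighborly, hence connected, and it is oriented by~$z$. By Poincar\'e duality, $\dim H^p(K;\F)$ equals the rank of pairing~\eqref{eq_pairing}, which is~$\beta$.
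\end{proof}

\begin{remark}
For type $(8,8,1)$ we have $n=27$, $\varepsilon=63206$, and $r=37180$. So $N=100386$, which agrees with the number of $16$-simplices of the complexes in~\cite{Gai22}.
\end{remark}

\section{The cup product in the face ring}\label{section_cocycles}

For a manifold, Novik and Swartz~\cite{NoSw09a} showed that the cohomology contributes to the socle of an Artinian reduction of the face ring. We need such socle elements for an arbitrary complex, and we need to integrate their products. The passage from cochains to polynomials below is familiar from the theory of stresses, cf.~\cite{Lee96}. The descent in the proof of Proposition~\ref{propos_cup} is in the spirit of the partition complex~\cite{AdYa20}.

\subsection{Polynomials associated with a cochain}

For an ordered simplex $\rho=(w_0,\ldots,w_j)$, put
$$
u_\rho=u_{w_0}\wedge\cdots\wedge u_{w_j},\qquad u_{\partial\rho}=\sum_{i=0}^j(-1)^iu_{w_0}\wedge\cdots\wedge\widehat{u_{w_i}}\wedge\cdots\wedge u_{w_j}.
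$$
For a $j$-cochain~$a$, define
$$
\Phi(a)=\sum_\rho a(\rho)x_\rho u_\rho\in S_{j+1}\otimes\Lambda^{j+1}U,\qquad
\Psi(a)=\sum_\rho a(\rho)x_\rho u_{\partial\rho}\in S_{j+1}\otimes\Lambda^jU,
$$
where each $j$-simplex is taken once, with either orientation. For $j=-1$, we have $\Phi(a)=a(\varnothing)$. The coordinates of these elements in the standard bases~$e_J$, $J\subseteq\{0,\ldots,d\}$, will be denoted by~$\Phi_J(a)$ and~$\Psi_J(a)$.

We write $\equiv$ for congruence modulo~$I_K$. The identities $u_{(v,\rho)}=u_v\wedge u_\rho$ and $u_{\partial(v,\rho)}=u_\rho-u_v\wedge u_{\partial\rho}$, in which both sides vanish if $v\in\rho$, give
\begin{equation}\label{eq_chain}
\Phi(\delta a)\equiv\theta\wedge\Phi(a),\qquad \Psi(\delta a)\equiv\ell\,\Phi(a)-\theta\wedge\Psi(a).
\end{equation}
Modulo~$I_K$, the products $x_s\Phi(a)$ and $x_s\Psi(a)$ depend only on the restriction of~$a$ to $\st(s,K)$. So for a cocycle~$a$ of positive degree, \eqref{eq_local} and~\eqref{eq_chain} yield
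\begin{align}
\theta\wedge\Phi(a)&\equiv0,\label{eq_Koszul}\\
x_v\Phi(a)&\equiv x_v\,\theta\wedge\Phi(a_v),\label{eq_Phi}\\
x_v\Psi(a)&\equiv x_v\ell\,\Phi(a_v)-x_v\,\theta\wedge\Psi(a_v).\label{eq_Psi}
\end{align}
By~\eqref{eq_Phi} and~\eqref{eq_intersection},
\begin{equation}\label{eq_in_I}
\Phi_J(a)\in I\quad\text{for every cocycle $a$ with $1\le\deg a\le d-1$.}
\end{equation}

\subsection{The basic formula}

For a simplex $s=(v_0<\cdots<v_i)$, let $s^*$ be the cochain that equals~$1$ on~$s$ and vanishes on the other $i$-simplices. For a cochain~$b$, put $b^s=s^*\smile b$. Then $\Phi(b^s)$ is divisible by~$x_s$, and $b=\sum_{v\in V}b^v$.

\begin{propos}\label{propos_cup}
Let $a$ and~$b$ be cocycles of positive degrees~$j$ and~$k$, where $j+k=d$, and let $L\subset\{0,\ldots,d\}$ have $k+1$ elements.
\begin{enumerate}
\item If $|J|=j$, then $\sum_v\int\Phi_J(a_v)\Phi_L(b^v)$ equals $\pm\langle ab,z\rangle$ if $J\cap L=\varnothing$, and equals~$0$ otherwise.
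\item If $|J|=j+1$, then $\int\Phi_J(a)\Phi_L(b)$ equals $\pm\langle ab,z\rangle\theta_i$ if $J\cap L=\{i\}$, and equals~$0$ if $|J\cap L|>1$.
\end{enumerate}
\end{propos}

\begin{proof}
For $0\le i\le j$, put
$$
T_i=\sum_{\dim s=i}\int\Phi(a_s)\otimes\Phi(b^s)\in\Lambda^{j-i}U\otimes\Lambda^{k+i+1}U.
$$
Here the polynomial coefficients are multiplied and then integrated. Their products have degree $d+1$, so the integrals lie in~$\kk$.

Since $b$ is a cocycle, $\delta b^s=\sum_t[t:s]\,b^t$. Using the $P$-linearity of the integral and then~\eqref{eq_chain} and~\eqref{eq_contraction}, we obtain, for $i<j$,
\begin{equation}\label{eq_descent}
\begin{split}
(1\otimes\theta\wedge)\,T_i&=\sum_{\dim t=i+1}\int\Phi\Bigl(\sum_s[t:s]\,a_s\Bigr)\otimes\Phi(b^t)\\
&=(-1)^{i+1}\sum_{\dim t=i+1}\int\Phi(\delta a_t)\otimes\Phi(b^t)=(-1)^{i+1}(\theta\wedge{}\otimes1)\,T_{i+1}.
\end{split}
\end{equation}
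The use of~\eqref{eq_contraction} is legitimate because $x_t$ divides~$\Phi(b^t)$.

Identify $\Lambda^{d+1}U$ with~$\kk$ by means of the determinant, and let a tensor $\alpha\otimes\alpha'$ act by $\omega\mapsto(\omega\wedge\alpha')\,\alpha$. Then $T_i$ becomes an endomorphism of~$\Lambda^{j-i}U$. Substituting an arbitrary vector $\xi\in U$ for~$\theta$ in~\eqref{eq_descent}, we get
$$
T_i(\omega\wedge\xi)=(-1)^{i+1}\,\xi\wedge T_{i+1}(\omega),\qquad\omega\in\Lambda^{j-i-1}U.
$$
So if $T_{i+1}$ is multiplication by a scalar~$\lambda$, then $T_i$ is multiplication by~$(-1)^j\lambda$. On the other hand, $\sum_{\dim s=j}a(s)\,b^s=a\smile b$. By Proposition~\ref{propos_integral},
$$
T_j=\int\Phi(a\smile b)=\sum_\sigma(a\smile b)(\sigma)\,\frac{z_\sigma}{[\sigma]}\,[\sigma]=\langle ab,z\rangle.
$$
Thus $T_0$ is multiplication by $\pm\langle ab,z\rangle$, which is assertion~(1). By~\eqref{eq_Phi},
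$$
\int\Phi(a)\otimes\Phi(b)=\sum_v\int\Phi(a)\otimes\Phi(b^v)=(\theta\wedge{}\otimes1)\,T_0,
$$
and assertion~(2) follows.
\end{proof}

\subsection{Linear independence}

Consider the homogeneous ideal
$$
I'=(\theta)+\sum_{v\in V}x_vI^v\subseteq I.
$$
It contains~$I_K$, and it contains~$x_vI$ for every~$v$.

\begin{lem}\label{lem_Phi}
The elements~$\Phi_J(a_i)$, where $|J|=p+1$ and $1\le i\le\beta$, are linearly independent in~$I_{p+1}/I'_{p+1}$. The elements~$\Phi_L(b_i)$, where $|L|=q+1$ and $1\le i\le\beta$, are linearly independent in~$I_{q+1}/I'_{q+1}$.
\end{lem}

\begin{proof}
These elements lie in~$I$ by~\eqref{eq_in_I}. Let us check that $\int g\,\Phi(b)=0$ for every $g\in I'_{p+1}$ and every $q$-cocycle~$b$. If $g=\theta_if$, then the integral equals $\theta_i\int f\,\Phi(b)$, and the coordinates of $f\,\Phi(b)$ lie in~$I_{d+1}$. If $g\in x_vI^v$, then by~\eqref{eq_Phi} the integral equals $\theta\wedge\int g\,\Phi(b_v)$, and the coordinates of $g\,\Phi(b_v)$ lie in~$I_{d+1}$. In both cases we get zero.

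Suppose that $g=\sum\lambda_{i,J}\Phi_J(a_i)\in I'$. Let $L^c$ denote the complement of a $(q+1)$-element set~$L$ in $\{0,\ldots,d\}$. By~\eqref{eq_dual} and assertion~(2) of Proposition~\ref{propos_cup},
$$
0=\int g\,\Phi_L(b_k)=\sum_{l\in L}\pm\lambda_{k,L^c\cup\{l\}}\,\theta_l
$$
for all $k$ and~$L$. Hence all coefficients~$\lambda_{k,J}$ vanish. The argument did not use the inequality $p\le q$. Since $\langle b_ka_i,z\rangle=\pm\delta_{ik}$, it also proves the second assertion.
\end{proof}

\begin{lem}\label{lem_Psi}
Suppose that $p<q$. Then the elements~$\Psi_J(a_i)$, where $|J|=p$ and $1\le i\le\beta$, are linearly independent in $B_{p+1}/\ell B_p$.
\end{lem}

\begin{proof}
Recall that $\F=\F_2$ in this case. Suppose that $\sum\lambda_{i,J}\Psi_J(a_i)-\ell f\in I$, where $f\in S_p$. For each~$v$, put
$$
g_v=f-\sum_{i,J}\lambda_{i,J}\Phi_J\bigl((a_i)_v\bigr).
$$
By~\eqref{eq_Psi} we have $\ell g_v\in I^v$, so $g_v\in I^v$ by Proposition~\ref{propos_Lefschetz}. Since $x_v$ divides~$\Phi_L(b_k^v)$, it follows that $\int g_v\Phi_L(b_k^v)=0$. Summing over~$v$ and using assertion~(1) of Proposition~\ref{propos_cup}, we obtain
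$$
\lambda_{k,L^c}=\int f\,\Phi_L(b_k).
$$
The right-hand side is zero by~\eqref{eq_in_I}.
\end{proof}

\section{Proof of Proposition~\ref{propos_links}}\label{section_links}

We denote images in~$\bar S$ by a bar. Note that $\bar x_v\ne0$. Indeed, a non-zero linear combination of the~$\theta_i$ has at most~$d$ zero coefficients, whereas $x_v$ has $n-1>d$ of them.

\begin{lem}\label{lem_low}
\begin{enumerate}
\item $\bar I_p=0$ and $\bar I'_{p+1}=0$.
\item The images of the elements~$\Phi_J(a_i)$ form a basis of~$\bar I_{p+1}$.
\item $\dim B_{p+1}=h_p+\gamma$. If $p<q$, then $B_{p+1}$ is spanned by~$\ell B_p$ and the~$\Psi_J(a_i)$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $h_j=\dim\bar I_j+\dim B_j$, we have
\begin{equation}\label{eq_three}
\begin{split}
h_{p+1}-h_p={}&\bigl(\dim\bar I_{p+1}-\dim\bar I'_{p+1}\bigr)+\bigl(\dim\bar I'_{p+1}-\dim\bar I_p\bigr)\\
&+\bigl(\dim B_{p+1}-\dim B_p\bigr).
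\end{split}
\end{equation}
The first summand is at least $\binom{d+1}{p+1}\beta$ by Lemma~\ref{lem_Phi}.

The second summand is non-negative, since $\bar I'_{p+1}\supseteq\bar S_1\bar I_p$. Moreover, it can vanish only if $\bar I_p=0$. Indeed, its vanishing implies that $y_1\bar I_p=y_2\bar I_p$ for two different variables~$y_1$ and~$y_2$ of the polynomial ring~$\bar S$ (recall that $c\ge 2$). For $\bar I_p\ne0$ this is impossible, because the highest degrees in~$y_1$ on the two sides differ.

The third summand is at least~$\gamma$. For $p=q$ it is zero by~\eqref{eq_duality}. For $p<q$ it equals $\dim(B_{p+1}/\ell B_p)$ by Proposition~\ref{propos_Lefschetz}, and Lemma~\ref{lem_Psi} applies.

Comparing~\eqref{eq_three} with~\eqref{eq_extremal2}, we see that all three estimates are equalities. The lemma follows.
\end{proof}

\begin{lem}\label{lem_Hilbert}
For every vertex~$v$, we have $\dim B_j^v=\dim B^v_{d-j}=h_j$ if $0\le j\le p$, and $\dim B_j^v=h_p$ if $p\le j\le q$.
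\end{lem}

\begin{proof}
We have $\bar x_v\bar I^v_p\subseteq\bar I'_{p+1}=0$. As $\bar S$ is a domain, the ideal~$\bar I^v$ vanishes in degree~$p$ and hence in all lower degrees. Together with~\eqref{eq_duality}, this proves the first assertion, and the second one for $p=q$.

Let $p<q$. By~\eqref{eq_Psi} the images of the~$\Psi_J(a_i)$ in~$B^v$ lie in~$\ell B^v$. So Lemma~\ref{lem_low} gives $B^v_{p+1}=\ell B^v_p$, and therefore $B^v_{j+1}=\ell B^v_j$ for all $j\ge p$. Thus $\dim B^v_j$ does not increase for $j\ge p$. It equals~$h_p$ both at $j=p$ and at $j=q$, so it is constant in between.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propos_links}]
Summing the dimensions in Lemma~\ref{lem_Hilbert}, we get $\dim B^v=\varepsilon$. If a $(p+1)$-element set~$\rho$ were not a simplex of~$K$, then $\bar x_\rho$ would be a non-zero element of~$\bar I'_{p+1}$. So $K$ is $(p+1)$-neighborly. Finally, the proof of Lemma~\ref{lem_Phi} applies to any number of pairs of cocycles that satisfy~\eqref{eq_dual}. Since $\dim\bar I_{p+1}=\binom{d+1}{p+1}\beta$, the rank of pairing~\eqref{eq_pairing} cannot exceed~$\beta$.
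\end{proof}

\section{Proof of Proposition~\ref{propos_deletions}}\label{section_deletions}

Put $A=S/\bigl(I_K+(\theta)\bigr)$. Let $E\subset A$ be the subspace spanned by all~$\Phi_J(a_i)$ and, if $p<q$, also by all~$\Phi_L(b_i)$. By~\eqref{eq_Phi} every variable~$x_w$ annihilates~$E$, so $E$ is an ideal. Put $A'=A/E$. By~\eqref{eq_in_I} the algebra~$B$ is a quotient of~$A'$.

\begin{lem}\label{lem_A}
We have $\dim A'_j\le h_p+\gamma$ for $p<j\le q$, and $\dim A'_{q+1}\le h_p$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem_low}, the space $A'_{p+1}=B_{p+1}$ has dimension $h_p+\gamma$. This settles the case $p=q$, in which $\gamma=0$.

Let $p<q$. By Lemma~\ref{lem_low} again, $A_{p+1}$ is spanned by~$\ell A_p$, $E_{p+1}$, and the~$\Psi_J(a_i)$. By~\eqref{eq_Psi} we have $x_w\Psi_J(a_i)\in\ell A$ for all~$w$. Hence $A_{p+2}=\ell A_{p+1}$, and so $A_j=\ell^{\,j-p-1}A_{p+1}$ for all $j\ge p+2$. Since $\ell$ annihilates~$E_{p+1}$, we obtain
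$$
\dim A_j\le\dim A'_{p+1}=h_p+\gamma,\qquad j\ge p+2.
$$
It remains to note that $\dim E_{q+1}=\binom{d+1}{q+1}\beta=\gamma$ by Lemma~\ref{lem_Phi}.
\end{proof}

\begin{lem}\label{lem_generators}
For every vertex~$v$, we have $\dim(A'/x_vA')\le h_p+(q-p)\gamma$.
\end{lem}

\begin{proof}
The algebra $A'/x_vA'$ is a quotient of~$\bar S/\bar x_v\bar S$, whose components of degrees $0,\ldots,p$ have total dimension~$h_p$. For $p<j\le q+1$, the space $x_vA'_{j-1}$ maps onto $x_vB_{j-1}\cong B^v_{j-1}$, which has dimension~$h_p$ by Lemma~\ref{lem_Hilbert}. So, by Lemma~\ref{lem_A}, the component of degree~$j$ of $A'/x_vA'$ has dimension at most~$\gamma$ for $p<j\le q$ and vanishes for $j=q+1$. Since the algebra is generated in degree one, all higher components vanish too.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propos_deletions}]
The quotient of $\kk[K-v]=\kk[K]/(x_v)$ by~$(\theta)$ is $A/x_vA$. By Lemma~\ref{lem_generators} and the graded Nakayama lemma, the $P$-module $\kk[K-v]$ is generated by the coordinates of the~$\Phi(a_i)$, by the coordinates of the~$\Phi(b_i)$ if $p<q$, and by at most $h_p+(q-p)\gamma$ further elements.

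For $1\le j\le d-1$, let $\Omega_j$ be the $P$-module with generators~$g_J$, $|J|=j+1$, whose defining relations are the coordinates of
$$
\theta\wedge\sum_Jg_Je_J=0.
$$
This is the cokernel of the differential $\mathcal K_{j+2}\to\mathcal K_{j+1}$ in the Koszul complex of the variables $\theta_0,\ldots,\theta_d$ over~$P$. By exactness, $\Omega_j$ is isomorphic to the image of $\mathcal K_{j+1}\to\mathcal K_j$. So it is torsion-free of rank~$\binom dj$.

By~\eqref{eq_Koszul}, the coordinates of each~$\Phi(a_i)$ generate a quotient of~$\Omega_p$, and those of each~$\Phi(b_i)$ generate a quotient of~$\Omega_q$. Therefore $\kk[K-v]$ is a quotient of the direct sum of a free module of rank at most $h_p+(q-p)\gamma$ and $\kappa\beta$ torsion-free modules of rank $\binom dp=\binom dq$. The rank of this sum is at most~$r$.
\end{proof}

This completes the proof of Theorem~\ref{thm_main}.

\section{Proofs of Theorem~\ref{thm_planes} and the corollaries}\label{section_planes}

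\begin{proof}[Proof of Theorem~\ref{thm_planes}]
Suppose that $K$ has $3m+3$ vertices and two classes of degree~$m$ with non-zero product over a field~$\F$. Some homology class does not vanish on this product, so $K$ is extremal of type~$(m,m,1)$. By Theorem~\ref{thm_main}, $K$ is an $(m+1)$-neighborly orientable $\F$-homology $2m$-manifold with $\dim H^m(K;\F)=1$. Neighborliness and Poincar\'e duality show that the cohomology is one-dimensional in degrees $0$, $m$, and~$2m$ and vanishes in all other degrees. Hence $H^*(K;\F)=\F[a]/(a^3)$.

For $\F=\F_2$, Adams' theorem~\cite{Ada60} says that a space with this cohomology ring exists only for $m\in\{1,2,4,8\}$. This proves assertion~(1).

If $m\le4$, then $3m+3\le2m+8$, so $K$ is a combinatorial manifold by Corollary~\ref{cor_BD}. It is not a sphere. Assertion~(2) now follows from Theorem~\ref{thm_BK} and the uniqueness of~$\RP^2_6$ and~$\CP^2_9$.

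Under the hypothesis of assertion~(3), the first paragraph applies to every finite prime field. By the universal coefficient theorem, the links of non-empty simplices have the integral homology of spheres, and $K$ has the integral homology of~$\OP^2$. Since $\langle a'b',z\rangle=1$, the square of a generator of~$H^8(K;\Z)$ generates~$H^{16}(K;\Z)$. The complex~$K$ and its vertex links are $8$-neighborly, hence simply connected. By Theorem~\ref{thm_CE}, $|K|$ is a topological manifold.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_sets}]
Let $K$ be the complex generated by the sets $V\setminus\tau'$, $\tau'\in\CN$, and all one-element subsets of~$V$. By~(b), the sum~$z$ of the $2m$-simplices of~$K$ is a cycle mod~$2$, and the indicator function~$\chi$ of~$\CN$ is an $(m+1)$-cocycle of the full simplex on~$V$. By~(a), no member of~$\CN$ belongs to~$K$. Since $\delta\chi_v=\delta\chi_u=\chi$ by~\eqref{eq_local}, the cochains~$\chi_v$ and~$\chi_u$ restrict to $m$-cocycles of~$K$.

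Order~$V$ so that the $m+1$ elements of $\tau\setminus\{u\}$ come last, with $w$ the first of them. A simplex $\sigma=(s_0<\cdots<s_{2m})$ of~$K$ contributes to $\langle\chi_v\smile\chi_u,z\rangle$ if and only if the sets
$$
\tau_1=\{v,s_0,\ldots,s_m\},\qquad\tau_2=\{u,s_m,\ldots,s_{2m}\}
$$
belong to~$\CN$. In this case both of them meet $V\setminus\sigma\in\CN$, so $u,v\notin\sigma$. Further, $\tau_1$ meets~$\tau$, which forces $s_m\in\tau\setminus\{u\}$. Hence $s_m=w$ and $\tau_2=\tau$. Putting $D=\{s_0,\ldots,s_{m-1}\}$ and $D'=V\setminus(\tau\cup\{v\}\cup D)$, we have $\tau_1=D\cup\{v,w\}$ and $V\setminus\sigma=D'\cup\{v,u\}$. Conversely, each partition in~(c) gives the contributing simplex $D\cup(\tau\setminus\{u\})$. Thus $\langle\chi_v\smile\chi_u,z\rangle=1$, and Theorem~\ref{thm_planes} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_models}]
Put $\beta=\dim H^k(M;\Q)$, and let $K$ be an $n$-vertex complex homotopy equivalent to~$M$. Over any field~$\F$, the intersection form of~$M$ has rank $\dim H^k(M;\F)\ge\beta$. So $K$ is extremal of type $(k,k,\beta)$ over every field. By Theorem~\ref{thm_main}, it is a $(k+1)$-neighborly $\Z$-homology manifold. For $k=1$ it is a surface. For $k\ge3$ its vertex links are $3$-neighborly, and Theorem~\ref{thm_CE} applies. This proves assertion~(1).

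Suppose that a complex with at most $10$ vertices is homotopy equivalent to $S^2\times S^2$. Attaching pendant edges, we may assume that it has exactly $10$ vertices. Since $\binom63=2\binom53$, it is extremal of type $(2,2,2)$ over~$\F_2$. By Theorem~\ref{thm_main} and Corollary~\ref{cor_BD}, it is a $3$-neighborly combinatorial $4$-manifold with $10$ vertices. K\"uhnel and Lassmann~\cite{KuLa83} showed that no such manifold exists. On the other hand, $S^2\times S^2$ has a triangulation with $11$ vertices, see~\cite{Lut05}. This proves assertion~(2).
\end{proof}

\end{document}
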